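# Exact local smoothing for conformally invariant Schrödinger equations with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vega and Visciglia proved two-sided local smoothing estimates for the linear Schrödinger equation with a nonnegative potential $|x|^{-2}W(x/|x|)$. They also treated the mass-critical NLS with small data of finite energy and variance. We treat the potential and the nonlinearity together, for every bounded $W$ in the subcritical Hardy range. The data are arbitrary in $L^2$ in the defocusing case, and lie below the Gagliardo–Nirenberg mass in the focusing case. We compute the large-radius limit of the smoothing functional exactly, and prove the scale-invariant two-sided estimate under the optimal condition on $W$. The proof requires large-data scattering for anisotropic potentials, which we establish through a virial argument based on the arctangent of the dilation generator.

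## 1. Introduction

Let $n\ge3$, let $W\in L^\infty(\mathbb S^{n-1})$ be real, and put $V=|x|^{-2}W(x/|x|)$. Throughout we assume
$$\nu^2:=\tfrac{(n-2)^2}{4}+\inf\operatorname{spec}(-\Delta_{\mathbb S^{n-1}}+W)>0,\qquad \nu>0 .$$
By Hardy's inequality, $H=-\Delta+V$ has form domain $H^1$ and $\|H^{1/2}g\|_2\approx\|\nabla g\|_2$. We consider
$$i\partial_tu=Hu+\mu F(u),\qquad u(0)=f,\qquad F(u)=|u|^{4/n}u,\qquad \mu\in\{0,1,-1\},\tag{1.1}$$
and the smoothing functional
$$\mathcal I(R)=\frac1R\int_0^\infty\!\!\int_{|x|<R}|\nabla u|^2\,dx\,dt\in[0,\infty].$$

### Known results

Vega and Visciglia [VV2], extending their work [VV1] on the free equation, proved the following. We quote the arXiv version, whose equations are the complex conjugates of ours.

* If $\mu=0$ and $W\ge0$, then $\|f\|_{\dot H^{1/2}}^2\lesssim\liminf_{R\to\infty}\mathcal I(R)\le\sup_R\mathcal I(R)\lesssim\|f\|^2_{\dot H^{1/2}}$. The upper bound is due to Barceló, Ruiz and Vega [BRV].
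* If $\mu=\pm1$, $W=0$, $f\in H^1$, $|x|f\in L^2$ and $\|f\|_2$ is small, then the lower and upper limits of $\mathcal I(R)$ are comparable to $\|f\|^2_{\dot H^{1/2}}$, and
$$\sup_{R>R_0}\mathcal I(R)\lesssim \|f\|_{\dot H^{1/2}}^2+R_0^{2/n-1}\|f\|_{\dot H^{1/2}}^{4/n}.\tag{1.2}$$

In [VV3] they obtained an exact limit for the linear equation with bounded, repulsive, short-range potentials when $n\ge4$. Mizutani [M] proved linear upper smoothing bounds for $L^2$ data and subcritical potentials of inverse-square type.

Large-data $L^2$ scattering for (1.1) was proved by Dodson [D1, D2] for $W=0$, and recently by Liu [L] for constant $W$. I know of no such result for nonconstant $W$.

### New results

Put $q=2+4/n$, and let $m_W$ be the largest constant such that
$$\tfrac2q\|g\|_q^q\le(\|g\|_2/m_W)^{4/n}\|H^{1/2}g\|_2^2\qquad(g\in H^1).\tag{1.3}$$
For $W=0$ it equals $\|Q\|_2$, where $Q$ is the ground state [W]. Translating test functions to infinity shows that $m_W\le\|Q\|_2$ in general. Set $m_*=\infty$ if $\mu\ge0$, and $m_*=m_W$ if $\mu=-1$.

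**Theorem 1.** *Let $\|f\|_2\le m<m_*$. Then (1.1) has a global solution, and $u_+=\lim_{t\to\infty}e^{-it\Delta}u(t)$ exists in $L^2$. The following hold with constants $c,C>0$ depending only on $n,W,m$, infinite values being allowed.*

*(a) The limit of $\mathcal I(R)$ exists, and*
$$\lim_{R\to\infty}\mathcal I(R)=\tfrac12\|u_+\|_{\dot H^{1/2}}^2,\qquad c\|f\|_{\dot H^{1/2}}\le\|u_+\|_{\dot H^{1/2}}\le C\|f\|_{\dot H^{1/2}} .$$
*If $\mu=0$, the limit equals $\frac12\|H^{1/4}f\|_2^2$.*

*(b) If $\nu\ge\frac12$, and in particular if $W\ge0$, then*
$$c\|f\|_{\dot H^{1/2}}^2\le\sup_{R>0}\mathcal I(R)\le C\|f\|^2_{\dot H^{1/2}}.$$

*(c) For every $W$ with $\nu<\frac12$, the upper bound in (b) fails, already for $\mu=0$.*

*(d) One has $\displaystyle\liminf_{t\to\infty}\frac1t\int|x||u(t)|^2dx\ge2\|u_+\|^2_{\dot H^{1/2}}$.*

Thus the smallness, energy and variance hypotheses of [VV2] are removed, as is the extra term in (1.2). The sign condition on $W$ is replaced by the optimal condition, and the asymptotic inequalities become an identity. Part (a) also shows that $\lim\mathcal I(R)$ is finite exactly when $f\in H^{1/2}$. Part (d) makes the uniqueness theorems of [VV2] quantitative.

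For $\mu=0$ the constants are independent of $m$. If also $\nu\geq\frac12$, then (a) and (b) extend to all $f\in\dot H^{1/2}$ by density.

Theorem 1 rests on the following result, which is new for nonconstant $W$.

**Theorem 2.** *If $\|f\|_2\le m<m_*$, the solution of (1.1) is global and $\|u\|_{L^q(\mathbb R^{1+n})}\le C(n,W,m)$.*

The proof for constant $W$ in [L] uses $L^p$ bounds for wave operators, long-time Strichartz estimates, and separate arguments for frequency cascades and quasi-solitons. Our proof uses none of these. Its main ingredient is the following a priori bound. Put
$$d_K(g)=\big\|(|g|-K|x|^{-n/2})_+\big\|_2,\qquad r=\tfrac{2n}{n-2}.$$

**Theorem 3.** *For $m<m_*$ there are $\eta,C>0$, depending only on $n,W,m$, with the following property. Let $u$ be a solution on a compact interval $I$ with $\|u\|_2\le m$. If $\sup_{t\in I}d_K(u(t))\le\eta$ for some $K\ge1$, then $\|u\|_{L^2(I;L^{r,2})}\le CK^{4/n}$.*

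## 2. Tools

The pairing $\langle\cdot,\cdot\rangle$ is linear in its first argument, the Fourier transform is unitary, and $B_R=\{|x|<R\}$. Write
$$S(I)=L^q(I\times\mathbb R^n),\qquad X(I)=L^2(I;L^{r,2}),\qquad X'(I)=L^2(I;L^{r',2}).$$

**Strichartz estimates.** If $i\partial_tz=Hz+G$, then
$$\|z\|_{L^\infty L^2}+\|z\|_X+\|z\|_S\lesssim\|z(t_0)\|_2+\|G\|_{X'+L^{q'}_{t,x}}.\tag{2.1}$$
This is the global Strichartz theorem of Bouclet and Mizutani [BM], which extends [BPST]. It applies whenever $|V|+|x\cdot\nabla V|\lesssim|x|^{-2}$ and both $-\Delta+V$ and $-\Delta-V-x\cdot\nabla V$ dominate a positive multiple of $-\Delta$. Here both operators equal $H$.

The Hölder and Sobolev inequalities in Lorentz spaces give
$$\begin{gathered}\||x|^{-1}g\|_2\lesssim\|g\|_{L^{r,2}}\lesssim\|\nabla g\|_2,\qquad \||x|^{-1}g\|_{L^{r',2}}\lesssim\|g\|_2,\\ \||h|^{4/n}g\|_{L^{r',2}}\lesssim\|h\|_2^{4/n}\|g\|_{L^{r,2}},\qquad \|g\|_q^q\lesssim\|g\|_2^{4/n}\|g\|_{L^{r,2}}^2.\end{gathered}\tag{2.2}$$
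In particular $V:X\to X'$ is bounded, so $Vz$ may be treated as a forcing term in the free Duhamel formula.

**Local theory.** A solution is a function that lies in $C_tL^2\cap S$ on compact intervals and satisfies Duhamel's formula. The following are standard consequences of (2.1) and the bound $|F(a)-F(b)|\lesssim(|a|+|b|)^{4/n}|a-b|$; see [C, KV].

* Maximal solutions exist, are unique, conserve the $L^2$ norm, and lie locally in $X$.
* Small data give global solutions with small $S$ norm.
* A solution with finite $S$ norm in one time direction is global in that direction.
* *Stability.* Suppose $\tilde u_k$ is bounded in $L^\infty L^2\cap S(I)$ and solves the equation with an error tending to $0$ in $X'+L^{q'}$. If $\|u_k(t_0)-\tilde u_k(t_0)\|_2\to0$, then the true solutions $u_k$ exist on $I$ for large $k$, and $u_k-\tilde u_k\to0$ in $L^\infty L^2\cap S(I)$.

**The free equation.** A *symmetry* with parameters $(t_0,\lambda,y,\xi)$ is the map
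$$(\mathcal Gw)(t,x)=\lambda^{n/2}w_{y,\xi}(\lambda^2(t-t_0),\lambda x),\qquad w_{y,\xi}(t,x)=e^{i(x\cdot\xi-t|\xi|^2)}w(t,x-y-2t\xi).$$
Up to constant phases these maps form a group. They preserve the norms of $L^\infty L^2$, $X$ and $S$, and the equation with $W=0$. Those with $y=\xi=0$ preserve (1.1) for every $W$. We use three known facts.

* **Dodson's theorem** [D1, D2]. Theorem 2 holds for $W=0$.
* **Profile decomposition** [BV]. Let $(g_k)$ be bounded in $L^2$ and let $\delta>0$. Along a subsequence, there are finitely many $\phi^l\in L^2$ and symmetries $\mathcal G_k^l$ such that $\|e^{it\Delta}g_k-\sum_l\mathcal G^l_k(e^{it\Delta}\phi^l)\|_{S(\mathbb R)}\le\delta$.
* **Free asymptotics.** For $g\in L^2$, as $t\to\infty$,
$$|e^{it\Delta}g|=(2t)^{-n/2}|\hat g(x/2t)|+o_{L^2}(1).\tag{2.3}$$

## 3. Proof of Theorem 3

Bounded increasing functions of the dilation generator are known to have positive commutator with $-\Delta$; see Soffer [S], who uses $\tanh$. We use $\arctan$, because its relation to the resolvent lets the linear term absorb the nonlinear errors. Implicit constants in this section depend only on $n,W,m$.

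### Functions of the dilation generator

Let $U(s)g(x)=e^{ns/2}g(e^sx)$. Its generator is $D=x\cdot\nabla+\frac n2=i\Lambda$, with $\Lambda$ self-adjoint. For $0<\varepsilon\le1/n$ and $|a|\le1$, define
$$J_a=(1+a\varepsilon D)^{-1}=\int_0^\infty e^{-s}U(-a\varepsilon s)\,ds,\qquad T=i\arctan(\varepsilon\Lambda)=\mathrm{p.v.}\!\int_{\mathbb R}\frac{e^{-|s|/\varepsilon}}{2s}U(s)\,ds .$$
Put $J=J_1$ and $P=1-J=\varepsilon DJ$. Note that $J^*=J_{-1}$.

These operators are bounded on $L^p$, $1<p<\infty$, uniformly in $\varepsilon$ and $a$. Indeed, consider the isometry $g\mapsto e^{n\sigma/p}g(e^\sigma\omega)$ onto $L^p(\mathbb R\times\mathbb S^{n-1})$. It turns $U(s)$ into $e^{\gamma s}$ times a translation, where $|\gamma|=|\frac n2-\frac np|\le\frac1{2\varepsilon}$. Hence $\|J_a\|\le2$. The kernel of $T$ differs from the truncated Hilbert kernel $1_{|s|<\varepsilon}/(2s)$ by $O(1)$ in $L^1$, so $T$ is uniformly bounded too. Real interpolation gives uniform bounds on $L^{p,2}$.

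We have
$$T=J^*P+P^*T_1P,\qquad T_1:=T+\tfrac12\int_{-1}^1aJ_a\,da.\tag{3.1}$$
To check this, write $\lambda$ for $\varepsilon\Lambda$. The symbols of $J^*P$, $P^*P$ and $T_1$ are respectively
$$\frac{i\lambda}{1+\lambda^2},\qquad \frac{\lambda^2}{1+\lambda^2},\qquad i\arctan\lambda+i\frac{\arctan\lambda-\lambda}{\lambda^2}.$$
The operator $T_1$ is also uniformly bounded on $L^{p,2}$.

Homogeneity gives $H^\sigma U(s)=e^{2\sigma s}U(s)H^\sigma$. Therefore
$$H^\sigma J_a=(1+2\sigma a\varepsilon+a\varepsilon D)^{-1}H^\sigma\qquad(\sigma=\tfrac12,1).\tag{3.2}$$
It follows that
$$HJ^*-J^*H=2\varepsilon J^*HJ^*\ \text{ on }\operatorname{Dom}H,\qquad\|H^{1/2}J^*g\|_2\le2\|H^{1/2}Jg\|_2.\tag{3.3}$$

**Lemma 4.** *Let $i\partial_tz=Hz+G$ on $I$, with $L^2$ data and $G\in X'(I)$. Then*
$$\varepsilon\int_I\|H^{1/2}Jz\|_2^2\,dt+\operatorname{Re}\int_I\langle Tz,G\rangle\,dt\le\frac\pi2\|z\|^2_{L^\infty L^2}.\tag{3.4}$$
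*In particular, $\varepsilon^{1/2}\|H^{1/2}Jz\|_{L^2L^2}\lesssim\|z(t_0)\|_2+\|G\|_{X'}$.*

*Proof.* By (2.1) and lower semicontinuity, we may assume that the data and $G$ are smooth and compactly supported away from $x=0$. Then $z\in C^1L^2\cap C(\operatorname{Dom}H)$, and
$$\tfrac12\tfrac d{dt}\langle\arctan(\varepsilon\Lambda)z,z\rangle=\operatorname{Re}\langle Tz,Hz+G\rangle.$$
Put $h=H^{1/2}z$. The function $\operatorname{Re}\langle U(s)h,h\rangle=\langle\cos(s\Lambda)h,h\rangle$ is even in $s$, so
$$\operatorname{Re}\langle Tz,Hz\rangle=\int_0^\infty e^{-s/\varepsilon}\frac{\sinh s}{s}\langle\cos(s\Lambda)h,h\rangle\,ds=\langle\beta(\varepsilon\Lambda)h,h\rangle.$$
Using $\frac{\sinh s}s=\frac12\int_{-1}^1e^{-\tau s}d\tau$, we compute
$$\beta(\lambda)=\frac12\int_{-1}^1\frac{\varepsilon(1+\varepsilon\tau)}{(1+\varepsilon\tau)^2+\lambda^2}\,d\tau\ge\frac{\varepsilon}{(1+\varepsilon)^2+\lambda^2}.$$
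By (3.2), this gives $\operatorname{Re}\langle Tz,Hz\rangle\ge\varepsilon\|H^{1/2}Jz\|_2^2$. Integrating in time proves (3.4). The last assertion follows from (2.1) and the boundedness of $T$ on $X$. ∎

### The nonlinear estimate

Let $u$ be as in Theorem 3, with $I=[t_0,t_1]$. Choose $\varepsilon=(\eta/K)^{8/n}$, which is at most $1/n$ for small $\eta$. Put
$$v=Ju,\qquad w=Pu=u-v=\varepsilon Dv,$$
$$Y=\varepsilon^{1/2}\|H^{1/2}v\|_{L^2L^2},\qquad Z=\|w\|_X,\qquad E=\|F(u)-F(v)\|_{X'}+\|PF(u)\|_{X'}.$$
All three quantities are finite, by the local theory and Lemma 4. Also $\|v\|_2,\|w\|_2\le m$.

For almost every $t$ we have $u(t)\in L^q$, so $v(t)$ lies in the domain of $D$ on $L^q$. The map $F:L^q\to L^{q'}$ is $C^1$ in the real sense. We may therefore differentiate the identities $\|U(s)v\|_q^q=e^{2s}\|v\|_q^q$ and $F(U(s)v)=e^{2s}U(s)F(v)$ at $s=0$. This gives
$$\operatorname{Re}\langle w,F(v)\rangle=\tfrac{2\varepsilon}q\|v\|_q^q,\qquad PF(v)=J\big(F'(v)w-2\varepsilon F(v)\big).\tag{3.5}$$

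**Step 1: $E\lesssim\eta^{4/n}(Y+Z)$.** By (3.5),
$$E\lesssim\|(|u|+|v|)^{4/n}w\|_{X'}+\varepsilon\|F(v)\|_{X'}.$$
The operator $J$ preserves positivity, fixes $|x|^{-n/2}$, and is a contraction on $L^2$. The hypothesis therefore gives
$$|u|+|v|\le2K|x|^{-n/2}+b,\qquad \|b(t)\|_2\le2\eta.$$
By (2.2) and $w=\varepsilon(x\cdot\nabla v+\frac n2v)$,
$$\||x|^{-2}w\|_{L^{r',2}}\lesssim\||x|^{-1}w\|_2\lesssim\varepsilon\|\nabla v\|_2,\qquad\|F(v)\|_{L^{r',2}}\lesssim\|\nabla v\|_2 .$$
Hence $E\lesssim\eta^{4/n}Z+K^{4/n}\varepsilon^{1/2}Y=\eta^{4/n}(Y+Z)$.

**Step 2: $Z\lesssim1+Y+E$.** Take a smooth $G$, compactly supported away from $x=0$, with $\|G\|_{X'(I)}\le1$. Solve $i\partial_tz=Hz+G$ with $z(t_1)=0$. Testing (1.1) against $P^*z$ and using (3.3), we obtain
$$\tfrac d{dt}\langle w,z\rangle=2i\varepsilon\langle H^{1/2}v,H^{1/2}J^*z\rangle-i\mu\langle PF(u),z\rangle+i\langle w,G\rangle .$$
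By (2.1), (3.3) and Lemma 4,
$$\|z\|_{L^\infty L^2}+\|z\|_X+\varepsilon^{1/2}\|H^{1/2}J^*z\|_{L^2L^2}\lesssim1.$$
Integrating over $I$ gives $|\int_I\langle w,G\rangle dt|\lesssim1+Y+E$. The claim follows by duality.

**Step 3: $Y^2\lesssim1+EZ$.** By (3.1),
$$\langle Tu,F(u)\rangle=\langle w,F(v)\rangle+\langle w,F(u)-F(v)\rangle+\langle(T_1-1)w,PF(u)\rangle .$$
Thus (3.4) and (3.5) give
$$\varepsilon\int_I\Big(\|H^{1/2}v\|_2^2+\frac{2\mu}q\|v\|_q^q\Big)dt\le\frac\pi2m^2+CEZ .$$
The left side is at least $Y^2$ if $\mu\ge0$. If $\mu=-1$, it is at least $(1-(m/m_W)^{4/n})Y^2$ by (1.3). This proves the claim.

For small $\eta$, Steps 1 and 2 give $Z\lesssim1+Y$. Step 3 then gives $Y^2\lesssim1+\eta^{4/n}(1+Y)^2$. Fixing $\eta$ small enough, we conclude that $Y+Z\lesssim1$. Finally,
$$\|u\|_X\lesssim\varepsilon^{-1/2}Y+Z\lesssim K^{4/n}.\qquad∎$$

## 4. Proof of Theorem 2

We use the minimal-mass strategy of [TVZ], but extract only one profile. As in [KMVZZ, L], a profile that escapes the potential is compared with a solution of the equation with $W=0$. The next lemma is essentially [L, Lemma 2.10].

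**Lemma 5.** *If $a\in X(\mathbb R)$ and $|y_k|+|\xi_k|\to\infty$, then $\|Va_{y_k,\xi_k}\|_{X'}\to0$.*

*Proof.* By (2.2) and density, we may assume that $a$ is bounded and supported in $[-L,L]\times B_L$. Then
$$\|Va_{y_k,\xi_k}\|_{X'}^2\lesssim\||x|^{-1}a_{y_k,\xi_k}\|^2_{L^2L^2}\lesssim_a\int_{-L}^L\frac{dt}{1+|y_k+2t\xi_k|^2}.$$
The integral is at most $\pi/(2|\xi_k|)$. It also tends to $0$ along any subsequence on which $\xi_k$ is bounded. ∎

**Lemma 6.** *Let $z_k$ be bounded in $C_b(\mathbb R;L^2)$, with $G_k=(i\partial_t+\Delta)z_k$ bounded in $X'(\mathbb R)$. The following hold along subsequences.*

*(i) There is $z$ such that $z_k\to z$ in $L^1_{\rm loc}$ and almost everywhere, and $z_k(t)\rightharpoonup z(t)$ in $L^2$ for every $t$.*

*(ii) Suppose $\|z_k\|_{S(I_k)}=1$ for some intervals $I_k$. Then there are symmetries $\mathcal G_k$, with time parameters in $I_k$, such that $(\mathcal G_k^{-1}z_k)(0)\rightharpoonup\phi\ne0$.*

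*Proof.* Split $\mathbb R$ into $N$ intervals $I_{k,j}$ on each of which $\|G_k\|_{X'}\lesssim N^{-1/2}$. Apply the free Strichartz estimate on each interval and sum in $\ell^q$. We obtain $g_{k,j}$, bounded in $L^2$, such that
$$\Big\|z_k-\sum_{j=1}^N1_{I_{k,j}}e^{it\Delta}g_{k,j}\Big\|_{S(\mathbb R)}\lesssim N^{1/q-1/2}.\tag{4.1}$$

(i) Free solutions with bounded $L^2$ data are bounded in $L^2_{\rm loc}H^{1/2}_{\rm loc}$, by the classical local smoothing estimate. By the Aubin–Lions lemma they are precompact in $L^2_{\rm loc}$. Indicators of intervals are also precompact in $L^2_{\rm loc}$. Since $q>2$ and $N$ is arbitrary, (4.1) shows that $(z_k)$ is precompact in $L^1_{\rm loc}$. By the equation, the functions $t\mapsto\langle z_k(t),g\rangle$ are equicontinuous for each $g\in C_c^\infty$. This proves (i).

(ii) Fix a small $\delta>0$. Combine (4.1) with the profile decomposition, and approximate the profiles in $S$. This yields finitely many $w^l\in C_c(\mathbb R^{1+n})$ such that
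$$|z_k|\le\sum_l|\mathcal G_k^lw^l|+e_k,\qquad\|e_k\|_S\le\delta .$$
Therefore
$$1=\iint_{I_k\times\mathbb R^n}|z_k|^q\le C_\delta\sum_l\iint_{I_k\times\mathbb R^n}|z_k||\mathcal G_k^lw^l|^{q-1}+C\delta^{q-1}.$$
For some $l$, the corresponding integral is bounded below along a subsequence.

Put $\tilde z_k=(\mathcal G_k^l)^{-1}z_k$, and let $\tilde I_k$ be the transformed interval. The $L^1$ norm of $\tilde z_k$ on $(\tilde I_k\times\mathbb R^n)\cap\operatorname{supp}w^l$ is bounded below. We may assume that the endpoints of $\tilde I_k$ converge in $[-\infty,\infty]$. By (i), the limit of $\tilde z_k$ is nonzero at some time $\tau$ interior to the limiting interval. Composing $\mathcal G_k^l$ with translation by $\tau$ in time proves (ii). ∎

Let $\Sigma(m)$ be the supremum of $\|u\|_{S(I)}$ over all solutions on compact intervals with $\|u\|_2\le m$. Put $m_c=\sup\{m:\Sigma(m)<\infty\}$, which is positive by the small-data theory. Theorem 2 asserts that $m_c\ge m_*$. Suppose instead that $m_c<m_*$.

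**Lemma 7.** *Let $u_k$ be maximal solutions with $\limsup\|u_k\|_2\le m_c$. Suppose their $S$ norms both before and after times $t_k$ tend to infinity. Then, after dilations, a subsequence of $u_k(t_k)$ converges in $L^2$.*

*Proof.* Choose $I_k=[t_k,t_k']$ with $\|u_k\|_{S(I_k)}=1$. By (2.1) and (2.2), $Vu_k+\mu F(u_k)$ is bounded in $X'(I_k)$. Apply Lemma 6(ii) to the extension of $u_k|_{I_k}$ by the free flow. After time translations and dilations, we have $0\in I_k$ and
$$(\mathcal G_k^{-1}u_k)(0)\rightharpoonup\phi\ne0,\qquad\mathcal G_kw=w_{y_k,\xi_k}.$$
Convergent parameters can be absorbed into $\phi$. So we may assume that either $y_k=\xi_k=0$ (the *centred* case) or $|y_k|+|\xi_k|\to\infty$ (the *escaping* case). The *limit equation* is (1.1) in the centred case, and (1.1) with $W=0$ in the escaping case. Let $a$ be its maximal solution with $a(0)=\phi$.

We claim that $\|a\|_S=\infty$. Suppose not, so that $a$ is global and lies in $X(\mathbb R)$. Let $w_k$ solve (1.1) with data $u_k(0)-(\mathcal G_ka)(0)$. Weak convergence gives
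$$\limsup\|w_k(0)\|_2^2\le m_c^2-\|\phi\|_2^2.$$
Thus for large $k$ the $w_k$ are global and bounded in $S\cap X$.

By Lemma 6(i), $\tilde w_k=\mathcal G_k^{-1}w_k$ converges along a subsequence to some $w\in S$ with $w(0)=0$. Moreover $F(\tilde w_k)\rightharpoonup F(w)$ in $L^{q'}$, by boundedness and almost everywhere convergence.

Now pass to the weak limit in Duhamel's formula, tested against $g\in L^2$. In the centred case use the formula for $H$. In the escaping case use the free formula. There the potential contributes at most $C\|w_k\|_X\|V\mathcal G_k\zeta\|_{X'}$, where $\zeta(s)=e^{i(s-t)\Delta}g$, and this tends to zero by Lemma 5. In both cases $w$ solves the limit equation with zero data, so $w=0$.

Hence $\tilde w_k\to0$ almost everywhere. Put $e_k=F(a+\tilde w_k)-F(a)-F(\tilde w_k)$. For each $\delta>0$,
$$(|e_k|-\delta|\tilde w_k|^{q-1})_+\le C_\delta|a|^{q-1}.$$
The left side tends to zero in $L^{q'}$ by dominated convergence. Since $\tilde w_k$ is bounded in $S$ and $\delta$ is arbitrary, $\|e_k\|_{L^{q'}}\to0$.

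The function $\mathcal G_ka+w_k$ has the same data as $u_k$. It solves (1.1) with error $-\mu\mathcal G_ke_k$, plus $-V\mathcal G_ka$ in the escaping case. By Lemma 5 and stability, $\|u_k\|_S$ is bounded. This contradiction proves the claim.

We have $\|\phi\|_2\le m_c<m_*$, and $m_W\le\|Q\|_2$. Dodson's theorem therefore excludes the escaping case. In the centred case, the definition of $m_c$ forces $\|\phi\|_2=m_c$, so $u_k(0)\to\phi$ strongly.

By stability, $a$ has infinite $S$ norm backward in time. Choose $\tau<0$ with $\|a\|_{S([\tau,0])}=2$. Then $u_k\to a$ in $CL^2\cap S$ on $[\tau,0]$. Since $\|u_k\|_{S([t_k,0])}\le1$, we have $t_k\in[\tau,0]$ for large $k$. Along a subsequence $t_k\to t_*$, and $u_k(t_k)\to a(t_*)$. ∎

**End of the proof of Theorem 2.** Fix $m\in(m_c,m_*)$, and take $\eta$ from Theorem 3. The functional $d_K$ is dilation invariant and $1$-Lipschitz on $L^2$. Also $d_K(g)\to0$ as $K\to\infty$, for each $g\in L^2$.

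Consequently there is an integer $k$, with $m_c+1/k\le m$, that has the following property:

> If $\|u\|_2\le m_c+1/k$ and the $S$ norm of $u$ is at least $k$ on each side of $t$, then $d_k(u(t))\le\eta$.

Indeed, a sequence of counterexamples with $k\to\infty$ would contradict Lemma 7.

Let $u$ be any solution on a compact interval with $\|u\|_2\le m_c+1/k$. The times just described form a compact subinterval, possibly empty. On it, Theorem 3 and (2.2) bound the $S$ norm in terms of $k$ and $m$. On its complement the $S$ norm is at most $2k$. Thus $\Sigma(m_c+1/k)<\infty$, contradicting the definition of $m_c$. ∎

## 5. Proof of Theorem 1(a), (b) and (d)

All data in this section have $L^2$ norm at most $m$. By Theorem 2, we can split $\mathbb R$ into boundedly many intervals of small $S$ norm. Then (2.1) gives, for any two solutions,
$$\|u\|_X+\|u\|_S\lesssim1,\qquad\|u-\tilde u\|_{L^\infty L^2}\lesssim\|u(0)-\tilde u(0)\|_2.\tag{5.1}$$
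Since $Vu+\mu F(u)\in X'(\mathbb R)$, the limit $u_+$ exists. By (5.1), the map $f\mapsto u_+$ is Lipschitz in $L^2$.

### 5.1 The Morawetz identity

Call $\psi$ a *weight* if it is smooth and radial, with $|\partial^\alpha\psi|\lesssim\langle x\rangle^{1-|\alpha|}$ for $1\le|\alpha|\le4$. Primes denote radial derivatives. Put $M_\psi(g)=\operatorname{Im}\langle\nabla\psi\cdot\nabla g,g\rangle$ and
$$\mathcal Q_\psi(g)=\int\Big(\nabla^2\psi(\nabla g,\nabla\bar g)-\tfrac14\Delta^2\psi\,|g|^2+\frac{\psi'W}{|x|^3}|g|^2\Big)dx .$$
The next identity is the one used in [BRV, VV2]. We justify it for rough $W$.

**Lemma 8.** *If $f\in H^1$, then $\|\nabla u(t)\|_2\lesssim\|\nabla f\|_2$ for all $t$. For every weight $\psi$,*
$$\int_0^t\Big(\mathcal Q_\psi(u)+\frac\mu{n+2}\int\Delta\psi\,|u|^q\,dx\Big)ds=\tfrac12M_\psi(u(t))-\tfrac12M_\psi(f).\tag{5.2}$$

*Proof.* Let $A=\nabla\psi\cdot\nabla+\frac12\Delta\psi$. We first check that $\operatorname{Re}\langle Ag,Hg\rangle=\mathcal Q_\psi(g)$ for $g\in\operatorname{Dom}H$. Such a $g$ lies in $H^2$ away from the origin. If $\psi'$ vanishes near $0$, the formula follows by integration by parts, in which $V$ is differentiated only radially. In general, cut off $\psi'$ at scale $\delta$. Since $\psi'=O(|x|)$, the resulting errors are bounded by
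$$C\int_{B_\delta}\big(|Hg|^2+|\nabla g|^2+|x|^{-2}|g|^2\big),$$
which tends to $0$ with $\delta$.

Next put $F_k(z)=\min(|z|,k)^{4/n}z$ and $N_k(z)=\int_0^{|z|}F_k(s)ds\le|z|^q/q$. Solve (1.1) with $F_k$ in place of $F$ and with data $(1+H/k)^{-1}f$. Since $F_k$ is Lipschitz on $L^2$, the solution $u_k$ lies in $C^1L^2\cap C(\operatorname{Dom}H)$. It conserves mass and the energy $\frac12\|H^{1/2}u_k\|_2^2+\mu\int N_k(u_k)$; see [C, §3.3]. By (1.3), $\|\nabla u_k(t)\|_2\lesssim\|\nabla f\|_2$. Direct differentiation gives
$$\tfrac12\tfrac d{dt}M_\psi(u_k)=\mathcal Q_\psi(u_k)+\mu\int\Delta\psi\,\big(\tfrac12F_k(u_k)\bar u_k-N_k(u_k)\big).$$

The $F_k$ satisfy the same difference bound as $F$, uniformly in $k$, and $F_k(u)\to F(u)$ in $L^{q'}$. Stability therefore gives $u_k\to u$ in $L^\infty L^2$. Hence $u_k(t)\to u(t)$ weakly in $H^1$ and strongly in $L^q$.

It follows that the energy of $u(t)$ is at most that of $f$. Starting from time $t$ instead gives the reverse inequality. So the energy is conserved, and $u_k(t)\to u(t)$ strongly in $H^1$. Dominated convergence now gives (5.2). ∎

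### 5.2 Comparison of the $\dot H^{1/2}$ norms

We use nonlinear real interpolation, in the manner of Tartar. For $\tau>0$ put
$$\kappa_\tau(g)=\|\min(1,\tau|\xi|)\hat g\|_2,\qquad\text{so that}\qquad\int_0^\infty\kappa_\tau(g)^2\frac{d\tau}{\tau^2}=2\|g\|^2_{\dot H^{1/2}}.\tag{5.3}$$
Let $u^\tau$ be the solution with data $f^\tau=1_{|\nabla|\le1/\tau}f$. By (5.1) and Lemma 8,
$$\kappa_\tau(u(t))\le\|u(t)-u^\tau(t)\|_2+\tau\|\nabla u^\tau(t)\|_2\lesssim\|f-f^\tau\|_2+\tau\|\nabla f^\tau\|_2\lesssim\kappa_\tau(f).$$
Exchanging the times $0$ and $t$ gives the reverse bound. The norm $\kappa_\tau$ is continuous on $L^2$ and invariant under $e^{it\Delta}$. Hence
$$\kappa_\tau(u(t))\approx\kappa_\tau(f)\approx\kappa_\tau(u_+).$$
By (5.3), $\|u(t)\|_{\dot H^{1/2}}\approx\|f\|_{\dot H^{1/2}}\approx\|u_+\|_{\dot H^{1/2}}$, including infinite values. If $f\in H^{1/2}$, dominated convergence in (5.3) also gives
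$$e^{-it\Delta}u(t)\to u_+\ \ (t\to\infty),\qquad u^\tau_+\to u_+\ \ (\tau\to0)\qquad\text{in }\dot H^{1/2}.\tag{5.4}$$

For $\mu=0$, the map $f\mapsto u_+$ is a linear isometry intertwining $e^{-itH}$ with $e^{it\Delta}$. Therefore $\|u_+\|_{\dot H^{1/2}}=\|H^{1/4}f\|_2$.

### 5.3 The lower bounds

Let $f\in L^2$ and fix $s>0$. Take a vector field $\Phi$ with $\hat\Phi\in C_c^\infty(\{2s|\xi|<1\})$. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near $2s\operatorname{supp}\hat\Phi$. By nonstationary phase,
$$\Phi_R:=\chi(x/R)e^{isR\Delta}\Phi=e^{isR\Delta}\Phi+o_{H^1}(1)\qquad(R\to\infty).$$
Hence
$$\|\nabla u(sR)\|_{L^2(B_R)}\|\Phi_R\|_2\ge|\langle u(sR),\operatorname{div}\Phi_R\rangle|\longrightarrow|\langle u_+,\operatorname{div}\Phi\rangle| .$$
Taking the supremum over $\Phi$ with $\|\Phi\|_2=1$ gives
$$\liminf_{R\to\infty}\|\nabla u(sR)\|^2_{L^2(B_R)}\ge\int_{2s|\xi|<1}|\xi|^2|\hat u_+|^2d\xi .$$
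Since $\mathcal I(R)=\int_0^\infty\|\nabla u(sR)\|^2_{L^2(B_R)}ds$, Fatou's lemma yields
$$\liminf_{R\to\infty}\mathcal I(R)\ge\tfrac12\|u_+\|^2_{\dot H^{1/2}}.\tag{5.5}$$
This proves (a) when $f\notin H^{1/2}$, as well as the lower bound in (b).

For each $L>0$, (2.3) gives
$$\int\min(|x|/t,L)|u(t)|^2dx\to\int\min(2|\xi|,L)|\hat u_+|^2d\xi.$$
Letting $L\to\infty$ proves (d).

### 5.4 The matching upper bound

For a weight $\psi$ put $\psi_R=R\psi(\cdot/R)$. The quantity $|\langle\nabla\psi_R\cdot\nabla g,h\rangle|$ is at most $C\|\nabla g\|_2\|h\|_2$. By integration by parts and Hardy's inequality, it is also at most $C\|g\|_2\|\nabla h\|_2$. Interpolation, as in [BRV], gives
$$|\langle\nabla\psi_R\cdot\nabla g,h\rangle|\le C_\psi\|g\|_{\dot H^{1/2}}\|h\|_{\dot H^{1/2}}\quad\text{uniformly in }R.\tag{5.6}$$
For $g\in H^{1/2}$ we deduce
$$\lim_{R\to\infty}M_{\psi_R}(g)=0,\qquad\limsup_{t\to\infty}|M_{\psi_R}(e^{it\Delta}g)|\le\|\psi'\|_\infty\|g\|^2_{\dot H^{1/2}}.\tag{5.7}$$
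Indeed, by (5.6) it suffices to treat Schwartz functions. For these, the first statement follows from $|\nabla\psi_R|\lesssim|x|/R$. The second follows from (2.3), applied to $g$ and $\nabla g$.

Given $\delta>0$, choose a convex weight with $\psi=|x|^2/2$ on $B_1$ and $\|\psi'\|_\infty\le1+\delta$. For instance, let $\psi''$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $1+\delta$. Then
$$|\Delta^2\psi_R|+\frac{|\psi_R'|}{|x|^3}\le\frac{C_\delta}{R|x|^2},\qquad|\Delta\psi_R|\le\frac{C_\delta}R.$$
By (5.1) and (2.2), $\iint(|x|^{-2}|u|^2+|u|^q)\lesssim1$. For $f\in H^1$, let $t\to\infty$ in (5.2) with the weight $\psi_R$. Using (5.4), (5.6) and (5.7), we obtain
$$\mathcal I(R)\le\frac{1+\delta}2\|u_+\|^2_{\dot H^{1/2}}+\frac12|M_{\psi_R}(f)|+\frac{C_\delta}R.\tag{5.8}$$

This extends to $f\in H^{1/2}$: apply it to $f^\tau$, and let $\tau\to0$ using (5.4), (5.6) and lower semicontinuity. Now let $R\to\infty$ and then $\delta\to0$. Together with (5.5), this proves (a).

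### 5.5 The estimate for all radii

Assume $\nu\ge\frac12$ and take $\psi=\langle x\rangle$. We claim that
$$\mathcal Q_{\psi_R}(g)\gtrsim\frac1R\int_{B_R}\Big(|\nabla g|^2+\frac{|g|^2}{|x|^2}\Big)dx.\tag{5.9}$$
By scaling and density, we may assume that $R=1$ and $g\in C_c^\infty(\mathbb R^n\setminus\{0\})$. Write $g(\rho\omega)=\rho^{-(n-3)/2}\varphi(\rho,\omega)$, and put
$$\mathcal L=-\Delta_{\mathbb S^{n-1}}+W+\tfrac{(n-1)(n-3)}4\ \ge\ \nu^2-\tfrac14\ \ge\ 0 .$$
Recall that
$$\Delta^2\psi=\psi''''+\frac{2(n-1)}\rho\psi'''+(n-1)(n-3)\Big(\frac{\psi''}{\rho^2}-\frac{\psi'}{\rho^3}\Big).$$
One integration by parts gives, with norms and pairings in $L^2(\mathbb S^{n-1})$,
$$\mathcal Q_\psi(g)=\int_0^\infty\Big[\rho^2\psi''\|\partial_\rho\varphi\|^2+\frac{\psi'}\rho\langle\mathcal L\varphi,\varphi\rangle-\frac{\rho^2}4\Big(\psi''''+\frac{4\psi'''}\rho\Big)\|\varphi\|^2\Big]d\rho .$$
Here $\psi''=\langle\rho\rangle^{-3}$, $\psi'/\rho=\langle\rho\rangle^{-1}$ and $\psi''''+4\psi'''/\rho=-15\langle\rho\rangle^{-7}$. So all three terms are nonnegative. The claim (5.9) now follows from the inequalities
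$$\int_0^1\|\varphi\|^2d\rho\lesssim\int_0^1\big(\|\partial_\rho\varphi\|^2+\|\varphi\|^2\big)\rho^2d\rho,\qquad\|\nabla_\omega\varphi\|^2\le\langle\mathcal L\varphi,\varphi\rangle+C\|\varphi\|^2,$$
the first of which is Hardy's inequality on the three-dimensional ball.

Let $0\ne f\in H^1$ and put $\alpha=\|f\|^2_{\dot H^{1/2}}$. For $R_0>0$ set
$$\mathcal M=\sup_{R\ge R_0}\frac1R\int_0^\infty\!\!\int_{B_R}\Big(|\nabla u|^2+\frac{|u|^2}{|x|^2}\Big)dx\,dt.$$
This is finite by (5.8) and (5.1). From (5.2), (5.6), (5.9), §5.2 and $|\Delta\psi_R|\lesssim(R+|x|)^{-1}$, we get
$$\mathcal M\lesssim\alpha+\sup_{R\ge R_0}\ \sum_{\rho\in\{R,2R,4R,\dots\}}\frac1\rho\int_0^\infty\!\!\int_{B_\rho}|u|^q\,dx\,dt .$$

The embedding $\dot H^{1/2}\subset L^{2n/(n-1)}$ gives $\|u(t)\|^2_{L^2(B_\rho)}\lesssim\rho\alpha$. The Hölder and Sobolev inequalities on $B_\rho$ then give
$$\int_{B_\rho}|u|^q\le\|u\|^{4/n}_{L^2(B_\rho)}\|u\|^2_{L^r(B_\rho)}\lesssim(\rho\alpha)^{2/n}\int_{B_\rho}\Big(|\nabla u|^2+\frac{|u|^2}{|x|^2}\Big).$$
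Combining this with (5.1), each term of the sum is $\lesssim\min\{(\rho\alpha)^{2/n}\mathcal M,\ \rho^{-1}\}$. Splitting the sum at $\rho=\delta/\alpha$, we find
$$\mathcal M\lesssim\alpha+\delta^{2/n}\mathcal M+\alpha/\delta .$$
For a fixed small $\delta$ this yields $\mathcal M\lesssim\alpha$, uniformly in $R_0$. Approximation by $f^\tau$ extends the bound to $f\in H^{1/2}$. This proves (b). ∎

## 6. Sharpness

**Proof of Theorem 1(c).** Let $\mu=0$ and $0<\nu<\frac12$. Let $\Theta$ be a real ground state of $-\Delta_{\mathbb S^{n-1}}+W$, and let $0\ne b\in C_c^\infty((0,\infty))$ be real. With $\mathcal J_\nu$ the Bessel function, put
$$u(t,\rho\omega)=\Theta(\omega)\int_0^\infty e^{-itk^2}\rho^{-\frac{n-2}2}\mathcal J_\nu(k\rho)\,b(k)\,dk .$$
This is an $H^1$ solution of $i\partial_tu=Hu$, and $|\partial_\rho u|$ is even in $t$. By Plancherel's theorem in $t$, as $\rho\to0$,
$$\int_0^\infty|\partial_\rho u|^2dt=\frac\pi2\Theta^2\int_0^\infty\Big|\partial_\rho\big(\rho^{-\frac{n-2}2}\mathcal J_\nu(k\rho)\big)\Big|^2b(k)^2\frac{dk}k\approx\Theta^2\rho^{2\nu-n}.$$
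Here we used the power series of $\mathcal J_\nu$ and $\nu\ne\frac{n-2}2$. Thus $\mathcal I(R)\gtrsim R^{2\nu-1}\to\infty$ as $R\to0$. ∎

**The mass restriction.** If $\mu=-1$ and $W\le0$ is constant, there is a standing wave with $L^2$ norm $m_W$; see [L]. It has $\mathcal I(R)=\infty$ for every $R$. In these cases, which include $W=0$, the condition $m<m_*$ cannot be relaxed.

**The dependence on $m$.** The upper constants must grow with $m$, even for $\mu=1$ and $W=0$. Take $f=N\phi$, with $0\ne\phi\in C_c^\infty(B_1)$ real and $N$ large. Energy conservation gives $\|\nabla u\|_2\lesssim N^{1+2/n}$, so a smoothly localized mass changes at rate $O(N^{2+2/n})$. Hence $\int_{B_2}|u|^2\gtrsim N^2$ for $0\le t\le cN^{-2/n}$. Apply (5.2), (5.7) and (5.9) with $\psi=\langle x\rangle$. With constants independent of $N$, they give
$$\|u_+\|^2_{\dot H^{1/2}}\gtrsim\int_0^\infty\!\!\int_{B_2}|u|^q\gtrsim N^{2+2/n}\approx N^{2/n}\|f\|^2_{\dot H^{1/2}}.$$
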